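\documentclass[12pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\bj}{{\mathbf j}}
\newcommand{\bx}{{\mathbf x}}

\begin{document}

\title[Dedekind zeta values and products of $L$-values]{Linear independence of Dedekind zeta values and of products of Dirichlet $L$-values}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Dedekind zeta function of any imaginary quadratic field takes infinitely many
linearly independent, and hence infinitely many irrational, values at the positive even integers.
This follows from a general theorem on the linear independence of values of a Dirichlet series with
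periodic coefficients from powers of $\pi.$ Its proof rests on a multivariate identity for products of
Hurwitz zeta functions. As further applications, we establish the strong Chowla-Milnor conjecture for the
moduli $3,$ $4,$ $6$ in infinitely many weights of each parity, and we show that the products of $L$-values
and powers of $\pi$ of weight exactly $w$ span a space of dimension at least $w^{1-o(1)}$ over $\Q.$
\end{abstract}

\maketitle

\section{Introduction} \label{S1}

Let $f$ be a function on $\Z$ with period $q$ and algebraic values, not identically zero. For $\re s>1$
its Dirichlet series is
$$
L(s,f)=\sum_{n=1}^{\infty}\frac{f(n)}{n^s}=q^{-s}\sum_{a=1}^{q}f(a)\,\zeta(s,a/q),
$$
where $\zeta(s,x)=\sum_{n\ge 0}(n+x)^{-s}$ is the Hurwitz zeta function. If $k\ge 2$ is an integer and
$f(-n)=(-1)^kf(n),$ then $L(k,f)$ is an algebraic multiple of $\pi^k.$ No such evaluation is expected for
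the other parity, for instance for $\zeta(2n+1)$ or for the even values of
$\beta(s)=\sum_{n\ge0}(-1)^n(2n+1)^{-s}.$

In 1978, Ap\'ery \cite{ap} proved that $\zeta(3)$ is irrational. Ball and Rivoal \cite{br} showed that
infinitely many odd zeta values are linearly independent over $\Q,$ and Rivoal and Zudilin \cite{rz} did
the same for $\beta(2n).$ Fischler \cite{fi} replaced the explicit hypergeometric series of these papers by
linear forms obtained from Siegel's lemma and proved that
$$
\dim_{\Q}\bigl(\Q+\Q\zeta(3)+\Q\zeta(5)+\dots+\Q\zeta(s)\bigr)\ge 0.21\sqrt{s/\log s}
$$
for large odd $s.$ For bounds on the number of irrational values, see \cite{flsz} in the case of $\zeta$ and
\cite{fi2, kt} in the case of Dirichlet $L$-functions.

These results do not compare $L$-values with powers of $\pi.$ Such comparisons are known for a few individual
values. Calegari, Dimitrov and Tang \cite{cdt} proved that $1,$ $\zeta(2),$ $L(2,\chi_{-3})$ are linearly
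independent over $\Q,$ and Lai \cite{lai} proved the same for $1,$ $\zeta(3),$ $\zeta(4).$ The following three
problems require a comparison of this kind.

The first concerns the Dedekind zeta function $\zeta_F$ of a number field $F.$ If $F$ is totally real, then
$\zeta_F(2n)$ is a non-zero algebraic multiple of a positive power of $\pi$ by the Siegel-Klingen theorem, and so it is
transcendental. The simplest fields not covered by that theorem are the imaginary quadratic ones. For example,
$$
\zeta_{\Q(i)}(k)=\frac14\sum_{(a,b)\ne(0,0)}\frac{1}{(a^2+b^2)^k}=\zeta(k)\beta(k).
$$
Thus $\zeta_{\Q(i)}(2n)$ is irrational exactly when $\pi^{2n}\beta(2n)$ is, and the irrationality of
$\beta(2n)$ does not decide this. Murty and Pathak \cite{mp} studied a fixed odd argument as the field varies.
To our knowledge, there was no imaginary quadratic field for which infinitely many of the numbers
$\zeta_F(2n)$ were known to be irrational.

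The second problem is the Chowla-Milnor conjecture. In the strong form given by Gun, Murty and Rath \cite{gmr},
it asserts that for $k\ge2$ and $q\ge3$ the numbers
\begin{equation}
1, \qquad \zeta(k,a/q) \quad (1\le a<q,\ \gcd(a,q)=1)
\label{cm}
\end{equation}
are linearly independent over $\Q.$ The theorem of \cite{cdt} settles the cases $(k,q)=(2,3)$ and $(2,6).$
Lai and Li \cite{ll}, who obtained a partial result for fixed $k$ and large $q,$ record all other cases as open.

The third problem is to bound from below the dimension of the space spanned by the products
$\zeta(k_1)\cdots\zeta(k_m)$ of a fixed weight $k_1+\dots+k_m=w,$ or by the analogous products of
$L$-values. The bounds quoted above are compatible with this dimension being $1$ for every $w.$

The conjectured algebraic independence of $\pi$ and the relevant $L$-values would answer all three questions.
The recent preprint \cite{joint} concerns such a statement for a family that includes odd zeta values and even
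beta values. We have not examined its hypotheses or its proof, and we use nothing from it.

The main result of the present paper is Theorem \ref{t4}. Let $K$ be a number field, $r\ge2$ and $d\ge s.$
The theorem says that if $L(2,f),\dots,L(s,f)$ are linear combinations of $\delta$ complex numbers whose
coefficients are Laurent polynomials in $\pi$ over $K$ with exponents in $[-d,d],$ then
$$
[K:\Q]\,d\,\delta^{4r}\ge c(f,r)\,\frac{s^{2-1/r}}{\log^2 s}.
$$
We deduce that the numbers $\zeta_F(2n)$ span an infinite-dimensional space over $\Q$ for every imaginary
quadratic field $F.$ We also prove that the numbers (\ref{cm}) are linearly independent for $q=3,4,6$ and
infinitely many $k$ of each parity, and that the dimension in the third problem is at least $w^{1-o(1)}.$ The
method does not name any particular $k,$ and it does not give the full Chowla-Milnor conjecture.

The outline of the proof is Siegel's: the box principle, a zero estimate of Shidlovsky's type, and a determinant.
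We follow Fischler \cite{fi} in applying this scheme to zeta values, in the treatment of denominators, and in
asking of the zero estimate only that it control the constant term. The new ingredient is a telescoping identity
for products of $r$ shifted Hurwitz zeta functions. It expresses $M^r$ auxiliary functions, up to terms of lower
complexity, through only $O(M^{r-1})$ others. This saving pays for the powers of $\pi.$

\section{Background} \label{S2}

We collect four known facts. The first is a standard estimate for the denominators of derivatives of binomial
polynomials (compare \cite[\S 3]{fi}).

\medskip
\noindent {\bf Proposition A.} {\it For positive integers $\nu,\kappa,$ put
$$
\Delta(\nu,\kappa)=\prod_{k=1}^{\kappa}{\rm lcm}\,(1,\dots,\lfloor \nu/k\rfloor).
$$
Then $\Delta(\nu,\kappa)\le 3^{\nu(1+\log\kappa)}.$ If at most $\kappa$ numbers are deleted from $\gamma\le\nu$
consecutive integers, then $\Delta(\nu,\kappa)$ times the product of the remaining ones is divisible by $\gamma!.$}
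\medskip

Indeed, the exponent of a prime $p$ in $\Delta(\nu,\kappa)$ is $\sum_{e\ge1}\min(\kappa,\lfloor\nu/p^e\rfloor),$
and at least $\lfloor\gamma/p^e\rfloor-\min(\kappa,\lfloor\gamma/p^e\rfloor)$ of the remaining numbers are
divisible by $p^e.$ The upper bound follows from ${\rm lcm}\,(1,\dots,m)\le3^m.$

The second fact is a form of Gelfond's criterion \cite{ge}. We need its dependence on the degree of the field,
so we include the usual argument. Number fields are subfields of $\C,$ and the {\it size} of a polynomial over
the ring of integers ${\mathcal O}_K$ is the largest modulus of a conjugate of one of its coefficients.

\medskip
\noindent {\bf Proposition B.} {\it Let $K$ be a number field of degree $D,$ let $m\ge1$ and $h>0.$ Suppose that
for every large $n$ there is a non-zero $H_n\in{\mathcal O}_K[X]$ of degree at most $m$ and size at most $e^{hn}$
with $|H_n(\pi)|\le e^{-\tau n}.$ Then $\tau\le5Dmh.$}

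\begin{proof}
For a non-zero $Q\in K[X],$ let ${\sf M}(Q)$ be its Mahler measure, let ${\sf h}(Q)$ be the sum of the absolute
logarithmic heights of its roots, and put ${\sf e}(Q)=\log {\sf M}(Q)-\log|Q(\pi)|.$ Both ${\sf h}$ and ${\sf e}$ are
additive on products. We have ${\sf h}(H_n)\le hn+O(1),$ and the leading coefficient gives
${\sf M}(H_n)\ge e^{-(D-1)hn}.$

Suppose that $\tau>5Dmh.$ Then ${\sf e}(H_n)\ge(4Dm+1)hn.$ By additivity, for large $n$ some monic irreducible
factor $Q_n\in K[X]$ of $H_n$ satisfies
\begin{equation}
{\sf e}(Q_n)\ge 2D\bigl(m\,{\sf h}(Q_n)+hn\deg Q_n\bigr).
\label{gel}
\end{equation}
Assume that $Q=Q_n$ and $Q'=Q_{n+1}$ are distinct. By the product formula, and by writing the resultant as a
combination of $Q(\pi)$ and $Q'(\pi),$ we get
\begin{equation*}
\begin{split}
-D\bigl({\sf h}(Q)\deg Q'+{\sf h}(Q')\deg Q\bigr)-O(1)
&\le\log\frac{|{\rm Res}(Q,Q')|}{{\sf M}(Q)^{\deg Q'}{\sf M}(Q')^{\deg Q}} \\
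&\le-\min({\sf e}(Q),{\sf e}(Q'))+O(1).
\end{split}
\end{equation*}
Since ${\sf h}(Q),{\sf h}(Q')\le hn+O(1),$ inequality (\ref{gel}) shows that the left-hand side is at least
$-\frac12\min({\sf e}(Q),{\sf e}(Q'))-O(1).$ This is impossible for large $n,$ because ${\sf e}(Q_n)\to\infty.$
Hence $Q_n$ is eventually constant, which again contradicts ${\sf e}(Q_n)\to\infty.$
\end{proof}

The last two facts are used only in the applications.

\medskip
\noindent {\bf Proposition C.} \cite{ok}, \cite[\S 1]{gmr} {\it Let $k\ge2$ and $q\ge3.$ The numbers
$$
\zeta(k,a/q)+(-1)^k\zeta(k,1-a/q), \qquad 1\le a<q/2, \quad \gcd(a,q)=1,
$$
belong to $(\pi i)^k\,\Q(e^{2\pi i/q})$ and are linearly independent over $\Q.$}

\medskip
\noindent {\bf Proposition D.} \cite{hlx} {\it Let $A,B$ be non-zero $\Q$-subspaces of a number field, let $AB$ be
the span of the products of their elements, and let $H$ be the field $\{x: xAB\subset AB\}.$ Then
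$\dim AB\ge\dim A+\dim B-\dim H.$}

\section{The identities} \label{S3}

We work with the two functions
$$
u(t)=\sum_{k\ge1}\frac{f(k)}{(t+k/q)^2}=\sum_{a=1}^qf(a)\,\zeta(2,t+a/q), \qquad
v(t)=-\sum_{k\le0}\frac{f(k)}{(t+k/q)^2}.
$$
The first one generates the $L$-values:
\begin{equation}
u(t)=\sum_{k=2}^{\infty}(-1)^k(k-1)q^kL(k,f)\,t^{k-2}, \qquad |t|<1/q.
\label{gen}
\end{equation}
Both satisfy the same difference equation,
\begin{equation}
u(t)-u(t+1)=v(t)-v(t+1)=R(t):=\sum_{a=1}^q\frac{f(a)}{(t+a/q)^2},
\label{dif}
\end{equation}
and they are linked by the reflection formula
\begin{equation}
u(t)-v(t)=S(t):=\pi^2\sum_{a=1}^qf(a)h_a(t)^2, \qquad h_a(t):=\frac{1}{\sin\pi(t+a/q)}.
\label{ref}
\end{equation}

Let $r\ge2$ and $s\ge M\ge1$ be integers. Fix a set ${\mathcal C}\subset[0,1/(4q)]$ of $M$ points, and for
$c\in{\mathcal C}$ put
$$
U_c(x)=\prod_{c'\in{\mathcal C},\ c'\ne c}(e^{2\pi ix}-e^{2\pi ic'}), \qquad
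\Omega(x)=e^{-\pi ix}\prod_{c'\in{\mathcal C}}(e^{2\pi ix}-e^{2\pi ic'}),
$$
$$
g_c(t,x)=U_c(x)\bigl(u(t+x)-u(t+c)\bigr), \qquad
g^*_c(t,x)=U_c(x)\bigl(v(t+x)-v(t+c)\bigr).
$$

\begin{lemma} \label{l1}
For every $c\in{\mathcal C},$ we have
$$
g_c(t,x)-g_c^*(t,x)=\frac{\pi e^{-\pi ic}}{2i}\,\Omega(x)\sum_{a=1}^qf(a)
\bigl(h_a'(t+x)h_a(t+c)+h_a(t+x)h_a'(t+c)\bigr).
$$
\end{lemma}
\begin{proof}
By (\ref{ref}), the left-hand side is $U_c(x)(S(t+x)-S(t+c)).$ Apply the identity
$$
\frac{1}{\sin^2y}-\frac{1}{\sin^2z}=\sin(z-y)
\left(\frac{\cos y}{\sin^2y}\cdot\frac{1}{\sin z}+\frac{1}{\sin y}\cdot\frac{\cos z}{\sin^2z}\right)
$$
with $y=\pi(t+x+a/q),$ $z=\pi(t+c+a/q),$ and note that
$U_c(x)\sin\pi(c-x)=\frac{i}{2}e^{-\pi ic}\Omega(x).$
\end{proof}

Lemma \ref{l1} separates $x$ from $c$ with a number of terms that does not depend on $M.$ We write it as
\begin{equation}
g_c(t,x)-g_c^*(t,x)=\sum_{\nu=1}^{2q}A_\nu(t,x)B_\nu(t,c),
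\label{sep}
\end{equation}
where the $A_\nu$ are the functions $\Omega(x)h_a'(t+x)$ and $\Omega(x)h_a(t+x).$

Let $\Lambda=\C[[x_1,\dots,x_r]]/(x_1^s,\dots,x_r^s),$ and let $\Lambda^*$ be its dual space. An element
$\mu\in\Lambda^*$ acts on any function $\Theta$ holomorphic at $\bx=0$ through its Taylor series. We denote the
result by $\mu[\Theta],$ and we put $\|\mu\|=\max_{\ba}|\mu[\bx^{\ba}]|.$ Given a polynomial
$\lambda(t)\in\Lambda^*[t],$ our auxiliary functions are
\begin{equation}
\Phi_{\bj}(t)=\lambda(t)\Bigl[\,\prod_{l=1}^re^{2\pi ij_lx_l}u(t+x_l)\Bigr], \qquad \bj\in\{0,\dots,M-1\}^r.
\label{phi}
\end{equation}
For $\bc\in{\mathcal C}^r,$ $I\subset\{1,\dots,r\},$ $k\in I$ and $1\le\nu\le2q,$ we also define
\begin{align*}
\Psi_{I,\bc}(t)&=\lambda(t)\Bigl[\,\prod_{l\in I}g_{c_l}(t,x_l)\prod_{l\notin I}U_{c_l}(x_l)\Bigr], \\
E_{I,k,\nu,\bc}(t)&=\lambda(t)\Bigl[A_\nu(t,x_k)\prod_{l\in I,\,l<k}g^*_{c_l}(t,x_l)
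\prod_{l\in I,\,l>k}g_{c_l}(t,x_l)\prod_{l\notin I}U_{c_l}(x_l)\Bigr], \\
J_{I,\bc}(t)&=\sum_{k\in I}\sum_{\nu=1}^{2q}B_\nu(t,c_k)E_{I,k,\nu,\bc}(t).
\end{align*}
The function $E_{I,k,\nu,\bc}$ does not depend on $c_k.$ So there are at most $2^{r+1}qrM^{r-1}$ distinct
functions $E,$ against $M^r$ functions $\Phi_{\bj}.$ Put $t_0=-1/(2q).$

\begin{theorem} \label{t1}
Let $\deg\lambda\le N.$ Then
\begin{equation}
\Phi_{\bj}(t)=\sum_{\bc\in{\mathcal C}^r}\ \prod_{l=1}^r\frac{e^{2\pi ij_lc_l}}{U_{c_l}(c_l)}\
\sum_{I}\Psi_{I,\bc}(t)\prod_{l\notin I}u(t+c_l),
\label{id1}
\end{equation}
and there are polynomials $p_{I,\bc}$ of degree at most $N$ such that
\begin{equation}
\Psi_{I,\bc}(t)=p_{I,\bc}(t)+\frac{1}{2\pi i}\int_{t_0-i\infty}^{t_0+i\infty}\frac{J_{I,\bc}(z)}{t-z}\,dz,
\qquad \re t>t_0.
\label{id2}
\end{equation}
\end{theorem}
\begin{proof}
Lagrange's formula gives $e^{2\pi ijx}=\sum_ce^{2\pi ijc}U_c(x)/U_c(c)$ for $0\le j<M.$ Moreover,
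$U_c(x)u(t+x)=g_c(t,x)+U_c(x)u(t+c).$ Substituting this in (\ref{phi}) and expanding, we get (\ref{id1}).

Now fix $I$ and $\bc$ and omit them from the notation. Let $\Psi^*$ be defined like $\Psi$ with $g^*$ in place of
$g.$ Replacing the factors $g$ by $g^*$ one at a time and using (\ref{sep}), we obtain a telescoping sum which gives
$$
\Psi-\Psi^*=J.
$$
The function $\Psi$ is holomorphic and $O((1+|t|)^N)$ for $\re t\ge-5/(8q),$ and the same is true of $\Psi^*$ for
$\re t\le-3/(8q).$ In the common strip, $J$ is holomorphic and decays exponentially, because $A_\nu$ and $B_\nu$ do.

The last term of (\ref{id2}) defines a function $C_+$ to the right of the line $\re t=t_0$ and a function $C_-$ to
its left. Moving the path within the strip, we see that each of them continues slightly across the line, remains
bounded, and that $C_+-C_-=J.$ Hence $\Psi-C_+$ and $\Psi^*-C_-$ are restrictions of one entire function of growth
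$O((1+|t|)^N).$ By Liouville's theorem it is a polynomial of degree at most $N.$
\end{proof}

\section{Small linear forms} \label{S4}

Multiplying $f$ by a positive integer, we may assume that its values are algebraic integers. In this section and
the next two, $c_1,c_2,\dots$ are positive constants depending only on $q$ and $r,$ and $s$ is large in terms of
$q$ and $r.$ The integer $n$ tends to infinity. The constants implied by $\ll$ may depend on all the fixed data,
but not on $n.$

Put
$$
c_1=\bigl((2qr+1)2^rr!\bigr)^{1/r}, \qquad \ell=\lceil2rc_1s^{1-1/r}\rceil, \qquad M=r\ell, \qquad N=(2qr+1)n.
$$
For large $s$ we have $M\le s$ and
\begin{equation}
(2qr+1)\,2^rr!\,(rs/\ell+1)^r<s.
\label{par}
\end{equation}

Let $K$ be a number field of degree $D$ containing $i$ and the values of $f,$ and let $\omega_1,\dots,\omega_D$ be
a $\Z$-basis of ${\mathcal O}_K.$ Let $d\ge s$ be an integer with $Dd\le s^2.$ We set $P(t)=\binom{qt}{qn}^2$ and look for
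$\lambda$ in the form
\begin{equation}
\lambda(t)[\Theta]=\sum z_{\iota,k,\gamma,\ba}\,\omega_\iota\,\pi^k\binom{t}{\gamma}\,
[\bx^{\ba}]\Bigl(\Theta(\bx)\prod_{l=1}^rP(t+x_l)\Bigr).
\label{lam}
\end{equation}
Here $[\bx^{\ba}]$ extracts a Taylor coefficient, and the sum runs over $1\le\iota\le D,$ $0\le k<d,$
$0\le\gamma<n$ and $\ba\in\{0,\dots,s-1\}^r.$ There are $Dds^rn$ unknown integers $z_{\iota,k,\gamma,\ba},$ and
$\deg\lambda\le N.$ If they are not all zero, then $\lambda\ne0,$ since $\pi$ is transcendental and
$\prod_lP(t+x_l)$ is invertible in $\Lambda$ when $P(t)\ne0.$

\begin{theorem} \label{t2}
There is a constant $c_2$ with the following property. Put $w=c_2(Dds^{2-1/r})^{1/2}.$ For every large $n$ there are
integers $z_{\iota,k,\gamma,\ba}$ of modulus at most $s^n,$ not all zero, such that
$$
\Phi_{\bj}^{(b)}(m)\ll e^{-2wn} \qquad\text{for all } \bj,\quad 0\le m\le n,\quad 0\le b<s.
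$$
\end{theorem}
\begin{proof}
We shall take $c_2\le1,$ so that $c_2s^{5/4}\le w\le s^2.$ Write $W=wn.$ Let the unknowns have modulus at most
$s^n.$ From the inequality $|\binom{y}{\nu}|\le e^{\nu}(1+|y|/\nu)^{\nu}$ and Cauchy's estimate on $|x_l|=1,$ we get
for all $t\in\C$
\begin{equation}
\|\lambda(t)\|\le s^{2n}(1+|t|/n)^N\le\exp\bigl(\tfrac14\max(W,|t|)\bigr).
\label{nor}
\end{equation}

Each function $E$ has the form $\lambda(t)[\Theta(t,\bx)]$ with $\Theta$ independent of $n.$ The relevant Taylor
coefficients of $\Theta$ are bounded for $|\im t|\ge1.$ After multiplication by
$$
\sigma(t)=\sin^{r(s+1)}(\pi qt)\prod_{c\in{\mathcal C}}\sin^{2r}\bigl(\pi q(t+c)\bigr)
$$
they become entire and $\ll e^{4\pi qrs|\im t|}.$ Also $|\sigma(t)|\gg1$ on the line $\re t=t_0.$

We cover the segment $\Gamma=[t_0-iW,t_0+iW]$ by discs. Put $y_k=(5/4)^kn/s.$ The central disc has centre $t_0$ and
radius $y_0.$ The others have centres $t_0\pm iy_k$ and radii $y_k/4,$ for all $k\ge0$ with $y_k\le W.$ Since
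$W/y_0\le s^3,$ there are at most $c_3\log s$ discs. Let $\tilde E=\sigma E$ on the central disc and $\tilde E=E$ on
the others. By (\ref{nor}), $\tilde E$ is holomorphic and bounded by $e^W$ on the concentric disc of twice the
radius. So, for a disc with centre $t_1$ and radius $\rho,$
\begin{equation}
\bigl|\rho^m\tilde E^{(m)}(t_1)/m!\bigr|\le2^{-m}e^W, \qquad m\ge0.
\label{tay}
\end{equation}

Consider the following linear forms in the unknowns:
\begin{itemize}
\item[(i)] $\rho^m\tilde E^{(m)}(t_1)/m!$ for every $E,$ every disc and $0\le m<6W;$
\item[(ii)] $\Psi_{I,\bc}(m)$ for all $I,$ $\bc$ and $0\le m\le N.$
\end{itemize}
All of them have modulus at most $e^W.$ Since $M\le s\le w,$ their number is at most $c_4M^{r-1}W\log s,$ where
$c_4$ does not depend on $c_2.$ A disc of radius $e^W$ can be divided into at most $e^{9W}$ parts of diameter at
most $e^{-3W}.$ There are more than $\exp(Dds^rn^2\log s)$ vectors of unknowns with entries in $\{0,1,\dots,s^n\}.$
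Therefore the box principle applies as soon as
$$
Dds^r\ge9c_4M^{r-1}w^2.
$$
As $M^{r-1}\le c_5s^{r-2+1/r},$ this holds for a suitable $c_2.$ We obtain a non-zero vector with entries of
modulus at most $s^n$ for which all the forms (i), (ii) have modulus at most $e^{-3W}.$

By (i) and (\ref{tay}), we have $\tilde E\ll We^{-3W}$ on each disc. Hence $J_{I,\bc}\ll We^{-3W}$ on $\Gamma.$ On the
rest of the line $\re t=t_0,$ inequality (\ref{nor}) gives
$$
J_{I,\bc}(t)\ll\|\lambda(t)\|e^{-2\pi|\im t|}\ll e^{-6|\im t|}.
$$
So the integral in (\ref{id2}) is $\ll W^2e^{-3W}$ for $\re t\ge-1/(4q).$ By (ii), the same bound holds for
$p_{I,\bc}(0),\dots,p_{I,\bc}(N).$ Newton's interpolation formula then yields
$$
p_{I,\bc}(t)\ll N(4e)^NW^2e^{-3W}\ll e^{-2W}, \qquad |t|\le N.
$$
By Theorem \ref{t1}, $\Phi_{\bj}(t)\ll e^{-2W}$ for $|t|\le N,$ $\re t\ge-1/(4q).$ It remains to apply Cauchy's
estimate on the circles $|t-m|=1/(4q).$
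\end{proof}

Next we describe these small numbers as polynomials in the $L$-values. Let $Z_2,Z_3,\dots$ be indeterminates. In
accordance with (\ref{gen}) and (\ref{dif}), define power series in $y$ by
$$
u_0(y)=\sum_{k=2}^{\infty}(-1)^k(k-1)q^kZ_k\,y^{k-2}, \qquad u_{m+1}(y)=u_m(y)-R(m+y).
$$
For $\bj$ as in (\ref{phi}), $0\le m\le n$ and $0\le b<s,$ put
\begin{equation}
{\mathcal F}_{\bj,m,b}=[\eta^b]\,\lambda(m+\eta)\Bigl[\,\prod_{l=1}^re^{2\pi ij_lx_l}u_m(\eta+x_l)\Bigr].
\label{for}
\end{equation}
This is a polynomial of degree at most $r$ in $Z_2,\dots,Z_{2s}.$ Its value at $Z_k=L(k,f)$ is
$\Phi_{\bj}^{(b)}(m)/b!.$

\begin{lemma} \label{l2}
Let $\lambda$ be as in Theorem {\rm\ref{t2}}. There is a positive integer $Q\ll s^{c_6n}$ such that each
$Q{\mathcal F}_{\bj,m,b}$ is a polynomial in $\pi,Z_2,\dots,Z_{2s}$ over ${\mathcal O}_K,$ of degree at most $d+rs$ in $\pi$
and of size $\ll s^{c_6n}.$
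\end{lemma}
\begin{proof}
We have
$$
P(m+y)u_m(y)=\binom{qm+qy}{qn}^2u_0(y)-q^2\sum_{k=1}^{qm}f(k)\left(\frac{1}{qy+k}\binom{qm+qy}{qn}\right)^2.
$$
Since $m\le n,$ each $qy+k$ in this sum is one of the linear factors of the binomial coefficient. Put
$\Delta=\Delta(qn,2s).$ By Proposition A, the coefficients of $y^0,\dots,y^{2s-2}$ in the polynomials
$$
\binom{qm+qy}{qn}, \qquad \frac{1}{qy+k}\binom{qm+qy}{qn}, \qquad \binom{m+y}{\gamma}
$$
become integers after multiplication by $\Delta.$ By Cauchy's estimate on $|y|=1/(2q),$ they are $\ll(3e)^{qn}.$ The
exponentials in (\ref{for}) contribute powers of $\pi$ with exponents less than $rs,$ with coefficients in
$s!^{-r}\Z[i].$ So $Q=s!^r\Delta^{2r+1}$ has the required properties.
\end{proof}

\section{A zero estimate} \label{S5}

The following theorem shows that the polynomials (\ref{for}) cannot vanish simultaneously, whatever the values of
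the $Z_k.$

\begin{theorem} \label{t3}
Let $n$ be large in terms of $f,$ $r,$ $s,$ and let $\lambda\in\Lambda^*[t]$ be non-zero of degree at most $N.$ Then the
constant polynomial $1$ is a $\C$-linear combination of the polynomials ${\mathcal F}_{\bj,m,b}.$
\end{theorem}

We need some notation and two lemmas. The algebra $\Lambda$ acts on $\Lambda^*$ by $(g\mu)[\Theta]=\mu[g\Theta].$ Let
${\mathcal V}_0\subset\Lambda^*$ be the span of the values $\lambda(t),$ $t\in\C.$ Let ${\mathcal V}$ be the span of all
$g\mu$ with $\mu\in{\mathcal V}_0$ and $g$ a symmetric polynomial in $x_1,\dots,x_r.$ Put $T_l=e^{2\pi ix_l},$ and let
$\varrho$ be the rank of the map
$$
{\rm ev}:{\mathcal V}\to\C^{M^r}, \qquad \mu\mapsto\bigl(\mu[{\mathbf T}^{\bj}]\bigr)_{0\le j_l<M}.
$$
We shall use the classical fact that the $r!$ monomials $y_1^{a_1}\cdots y_r^{a_r}$ with $a_l\le r-l$ form a
homogeneous basis of $\C[y_1,\dots,y_r]$ over the ring of symmetric polynomials.

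\begin{lemma} \label{l3}
We have $\dim{\mathcal V}\le(rs/\ell+1)^r\varrho.$
\end{lemma}
\begin{proof}
The monomials ${\mathbf T}^{\ba}$ with $0\le a_l<s$ span $\Lambda.$ Divide the exponents by $\ell$ and apply the fact above
with $y_l=T_l^{\ell}.$ It follows that $\Lambda$ is spanned by the elements $g{\mathbf T}^{\bj},$ where $0\le j_l<r\ell=M$ and
$g$ runs through a basis of the symmetric polynomials of degree at most $rs/\ell$ in $T_1^{\ell},\dots,T_r^{\ell}.$ There
are at most $(rs/\ell+1)^r$ such $g,$ and each preserves ${\mathcal V}.$ The map $\mu\mapsto({\rm ev}(g\mu))_g$ is therefore
injective on ${\mathcal V},$ and each of its components has rank at most $\varrho.$
\end{proof}

Now consider the commutative algebra ${\mathcal B}=\Lambda[e_1,\dots,e_r]/(e_1^2,\dots,e_r^2),$ which acts on its dual
${\mathcal B}^*$ in the same way. We regard $\Lambda^*$ as the subspace of ${\mathcal B}^*$ consisting of the functionals that
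vanish on the ideal $(e_1,\dots,e_r).$ For a function $\phi,$ put
$$
G_\phi(t)=\prod_{l=1}^r\bigl(1+\phi(t+x_l)e_l\bigr)=\exp\Bigl(\,\sum_{k=0}^{s-1}\frac{\phi^{(k)}(t)}{k!}\,\theta_k\Bigr),
\qquad \theta_k=\sum_{l=1}^rx_l^ke_l.
$$
Clearly, $G_{\phi+\psi}=G_\phi G_\psi.$ Let $X_0(t)\in{\mathcal B}^*$ be the functional that applies $\lambda(t)$ to the
coefficient of $e_1\cdots e_r,$ and define
\begin{equation}
X_{k+1}(t)=G_{-R}(t)X_k(t+1), \qquad k\ge0.
\label{rec}
\end{equation}
Let $\kappa$ be the rank of the family $(X_k)_{k\ge0}$ over $\C(t).$ By (\ref{rec}), if one $X_k$ depends on its
predecessors, then so do all the later ones. Hence $X_0,\dots,X_{\kappa-1}$ are linearly independent over $\C(t).$

\begin{lemma} \label{l4}
All the $X_k$ take their values in one subspace ${\mathcal N}\subset{\mathcal B}^*$ of dimension $\kappa.$ This subspace
contains ${\mathcal V},$ and $\kappa\le2^rr!\dim{\mathcal V}.$
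\end{lemma}
\begin{proof}
For generic $t,$ let ${\mathcal N}(t)$ be the span of $X_0(t),\dots,X_{\kappa-1}(t).$ Its Pl\"ucker coordinates are rational
functions, so ${\mathcal N}(t)$ extends to a continuous map from the Riemann sphere to the Grassmannian. Put
${\mathcal N}={\mathcal N}(\infty).$ By (\ref{rec}) and continuity, ${\mathcal N}(t)=G_{-R}(t){\mathcal N}(t+1)$ for all non-real $t.$ In
view of (\ref{dif}), the subspaces $G_u(t){\mathcal N}(t)$ and $G_v(t){\mathcal N}(t)$ are invariant under $t\mapsto t+1.$ Since
$G_u(t+m)\to1$ and $G_v(t-m)\to1$ as $m\to+\infty,$ we get
\begin{equation}
G_u(t){\mathcal N}(t)={\mathcal N}=G_v(t){\mathcal N}(t).
\label{lim}
\end{equation}
By (\ref{ref}), ${\mathcal N}$ is stable under the unipotent element $G_S(t),$ and hence under its logarithm
$\sum_kS^{(k)}(t)\theta_k/k!.$ The function $S$ has a pole, because $f\ne0.$ So its derivatives are linearly independent
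over $\C,$ and ${\mathcal N}$ is stable under every $\theta_k.$ It is then stable under $G_u(t)^{-1},$ and (\ref{lim}) gives
${\mathcal N}(t)={\mathcal N}.$ This proves the first assertion.

Next,
$$
\theta_{k_1}\cdots\theta_{k_r}=e_1\cdots e_r\sum_{\tau}x_{\tau(1)}^{k_1}\cdots x_{\tau(r)}^{k_r},
$$
where $\tau$ runs over all permutations. The sums on the right span the images of the symmetric polynomials in
$\Lambda.$ Applying these products to the vectors $X_0(t)\in{\mathcal N},$ we see that ${\mathcal V}\subset{\mathcal N}.$

Finally, a functional on ${\mathcal B}$ has $2^r$ components in $\Lambda^*,$ and the components of $X_k(t)$ lie in
$\Lambda{\mathcal V}_0.$ Hence $\kappa\le2^r\dim\Lambda{\mathcal V}_0\le2^rr!\dim{\mathcal V}.$
\end{proof}

\subsection*{Proof of Theorem \ref{t3}.}
Suppose the assertion is false. Then there is a linear functional $\varphi$ on $\C[Z_2,Z_3,\dots]$ with $\varphi(1)=1$ that
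vanishes on all the ${\mathcal F}_{\bj,m,b}.$ Applying $\varphi$ coefficientwise, define
$$
Y_{\bj,m}(\eta)=\varphi\Bigl({\mathbf T}^{\bj}\prod_{l=1}^r\bigl(1+u_m(\eta+x_l)e_l\bigr)\Bigr)\in{\mathcal B}[[\eta]].
$$
Then $Y_{\bj,m+1}(\eta)=G_{-R}(m+\eta)Y_{\bj,m}(\eta).$ By (\ref{rec}) and (\ref{for}), for $m+k\le n$ we have
\begin{equation}
\langle X_k(m+\eta),Y_{\bj,m}(\eta)\rangle=\langle X_0(m+k+\eta),Y_{\bj,m+k}(\eta)\rangle\equiv0\pmod{\eta^s}.
\label{van}
\end{equation}

Let ${\mathcal D}(t)$ be the determinant of $X_0(t),\dots,X_{\kappa-1}(t)$ in a basis of ${\mathcal N}.$ It is a non-zero rational
function, and ${\mathcal D}(t)=O(|t|^{\kappa N})$ at infinity. Its poles come only from the factors $G_{-R}(t+k)$ with
$0\le k<\kappa\le2^rs^r.$ They are negative, and their total order is bounded independently of $n$ and $\lambda.$ So
${\mathcal D}$ has at most $\kappa N+O(1)$ zeros in $\C.$

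For $\mu\in{\mathcal V}$ we have $\langle\mu,Y_{\bj,m}(0)\rangle=\mu[{\mathbf T}^{\bj}].$ Since ${\mathcal V}\subset{\mathcal N},$ there are $\varrho$
indices $\bj$ for which the $Y_{\bj,m}(0)$ are linearly independent as functionals on ${\mathcal N}.$ Complete the
corresponding $Y_{\bj,m}(\eta)$ by constant functionals to a basis of ${\mathcal N}^*[[\eta]]$ over $\C[[\eta]].$ Computing the
determinant with this basis and using (\ref{van}), we find that ${\mathcal D}$ vanishes to order at least $s\varrho$ at each of
the points $m=0,1,\dots,n-\kappa.$ Thus
$$
s\varrho(n-\kappa)\le\kappa(2qr+1)n+O(1).
$$
For large $n$ this gives $s\varrho\le(2qr+1)\kappa.$ By Lemmas \ref{l3} and \ref{l4},
$$
s\varrho\le(2qr+1)\,2^rr!\,(rs/\ell+1)^r\varrho.
$$
Here $\varrho\ge1$ by Lemma \ref{l3}, since ${\mathcal V}\ne0.$ This contradicts (\ref{par}). \qed

\section{Linear independence from powers of $\pi$} \label{S6}

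\begin{theorem} \label{t4}
Let $f$ be a non-zero periodic function with algebraic values, and let $r\ge2$ be an integer. There is a constant
$c=c(f,r)>0$ with the following property. Let $K$ be a number field, let $d\ge s\ge2$ and $\delta\ge1$ be integers, and
let $\xi_1,\dots,\xi_\delta$ be complex numbers such that
\begin{equation}
L(k,f)\in\sum_{\nu=1}^{\delta}\ \sum_{|j|\le d}K\pi^j\xi_\nu, \qquad 2\le k\le s.
\label{hyp}
\end{equation}
Then
$$
[K:\Q]\,d\,\delta^{4r}\ge c\,\frac{s^{2-1/r}}{\log^2s}.
$$
\end{theorem}
\begin{proof}
We make some reductions, each of which changes only the constant $c.$ We may assume that $s$ is large, that $K$
contains $i$ and the values of $f,$ and that $\xi_1=1.$ Replacing $s$ by $\lfloor s/2\rfloor,$ we may assume that
(\ref{hyp}) holds for $2\le k\le2s.$ Put $D=[K:\Q].$ If $Dd>s^2,$ there is nothing to prove. Otherwise we are in the
situation of Section \ref{S4}, and for each large $n$ we take $\lambda$ from Theorem \ref{t2}.

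Write $L(k,f)=\sum_\nu a_{k,\nu}(\pi)\xi_\nu,$ where the $a_{k,\nu}$ are Laurent polynomials over $K$ with exponents in
$[-d,d].$ They do not depend on $n.$ In the polynomials $Q{\mathcal F}_{\bj,m,b}$ of Lemma \ref{l2}, replace $\pi$ by an
indeterminate $X$ and $Z_k$ by
$$
a_{k,1}(X)+\sum_{\nu=2}^{\delta}a_{k,\nu}(X)\,\Xi_\nu.
$$
Then multiply by $X^{rd}$ and by a fixed integer clearing the denominators. We obtain a family of polynomials
${\mathcal G}\in{\mathcal O}_K[X,\Xi_2,\dots,\Xi_\delta]$ of size $\ll s^{c_6n}$ and of degree at most $(3r+1)d$ in $X.$ They involve at most
$\delta^r$ monomials in the variables $\Xi_\nu.$ By Theorem \ref{t2}, and since $w\ge c_6\log s,$
\begin{equation}
{\mathcal G}(\pi,\xi_2,\dots,\xi_\delta)\ll e^{-wn}.
\label{sma}
\end{equation}

By Theorem \ref{t3}, the constant $1$ lies in the $\C$-span of the polynomials ${\mathcal G}(\pi,\Xi).$ Choose from the family a basis
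${\mathcal G}_1(\pi,\Xi),\dots,{\mathcal G}_p(\pi,\Xi)$ of this span, so that $1\le p\le\delta^r,$ and write
$$
1=\sum_{k=1}^p\alpha_k{\mathcal G}_k(\pi,\Xi).
$$
The matrix of the coefficients of ${\mathcal G}_1,\dots,{\mathcal G}_p$ with respect to the monomials in $\Xi$ has a minor
$H_n\in{\mathcal O}_K[X]$ of order $p$ with $H_n(\pi)\ne0.$ By Cramer's rule, each $H_n(\pi)\alpha_k$ is zero or, up to sign,
a minor of order $p-1$ evaluated at $\pi.$ Put $h=2c_6\delta^r\log s.$ Substituting $\Xi_\nu=\xi_\nu$ and using (\ref{sma}),
we get for large $n$
$$
|H_n(\pi)|\le e^{-(w-h)n}.
$$
The polynomial $H_n$ has size at most $e^{hn}$ and degree at most $(3r+1)d\delta^r.$ Proposition B now gives
$$
c_2(Dds^{2-1/r})^{1/2}=w\le c_7\,Dd\,\delta^{2r}\log s,
$$
and the theorem follows on squaring.
\end{proof}

Taking $r=2$ and $d=s,$ we get the following.

\begin{corollary} \label{co1}
For every number field $K,$ the numbers $L(k,f)/\pi^k$ with $2\le k\le s$ span over $K$ a space of dimension at least
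$c\,s^{1/16}(\log s)^{-1/4}$ for large $s,$ where $c=c(f,K)>0.$
\end{corollary}

In particular, infinitely many of the numbers $\beta(2n)/\pi^{2n}$ are irrational. Larger values of $r$ allow much higher
powers of $\pi.$

\begin{corollary} \label{co2}
Let $K$ be a number field and $0<\varepsilon<1.$ For infinitely many $k,$ the number $L(k,f)$ is not a $K$-linear
combination of the powers $\pi^j$ with $|j|\le k^{2-\varepsilon}.$
\end{corollary}
\begin{proof}
Otherwise (\ref{hyp}) holds for all $s$ with $d=\lceil s^{2-\varepsilon}\rceil$ and a fixed $\delta:$ as the $\xi_\nu$ we take $1$
and the finitely many exceptional values. This contradicts Theorem \ref{t4} with $r>1/\varepsilon.$
\end{proof}

\section{Dedekind zeta values and the Chowla-Milnor conjecture} \label{S7}

We now turn to the first two problems of the Introduction.

\begin{theorem} \label{t5}
Let $F$ be an imaginary quadratic field. There is a constant $c=c(F)>0$ such that, for large $s,$
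$$
\dim_{\Q}\bigl(\Q\zeta_F(2)+\Q\zeta_F(4)+\dots+\Q\zeta_F(2s)\bigr)\ge c\,\frac{s^{1/16}}{(\log s)^{1/4}}.
$$
In particular, $\zeta_F(2n)$ is irrational for infinitely many $n.$ The same assertions hold for
$\zeta_F(3),\zeta_F(5),\dots,\zeta_F(2s+1).$
\end{theorem}
\begin{proof}
We have $\zeta_F(k)=\zeta(k)L(k,\chi),$ where $\chi$ is an odd quadratic character of some modulus $q\ge3.$ Put
$K=\Q(i,e^{2\pi i/q}).$ For odd $k,$ Proposition C gives $L(k,\chi)\in K\pi^k.$ For even $k,$ Euler's formula gives
$L(k,\chi)\in\Q\,\pi^{-k}\zeta_F(k).$ So we may apply Theorem \ref{t4} to the values $L(k,\chi),$ $k\le2s,$ with $r=2$ and $d=2s,$
taking for the $\xi_\nu$ the number $1$ and a basis of the space in question. This proves the first assertion.

For the odd values we argue in the same way with $f=1.$ Here $\zeta(k)\in\Q\pi^k$ for even $k,$ and
$\zeta(k)\in K\pi^{-k}\zeta_F(k)$ for odd $k,$ because $L(k,\chi)\ne0.$
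\end{proof}

\begin{theorem} \label{t6}
Let $q\ge3$ and $\epsilon=\pm1.$ For large $s,$ there are at least $c(q)s^{1/16}(\log s)^{-1/4}$ integers $k\in[2,s]$ with
$(-1)^k=\epsilon$ for which the numbers {\rm(\ref{cm})} span a space of dimension at least $\varphi(q)/2+2$ over $\Q.$ Here
$c(q)>0$ and $\varphi$ is Euler's function.
\end{theorem}
\begin{proof}
Let $f$ have period $q,$ with $f(1)=1,$ $f(-1)=-\epsilon$ and $f=0$ on the other residue classes. Then
$$
q^kL(k,f)=\zeta(k,1/q)-\epsilon\,\zeta(k,1-1/q).
$$
Put $K=\Q(i,e^{2\pi i/q}),$ and let ${\mathcal K}$ be the set of $k\in[2,s]$ with $L(k,f)\notin K+K\pi^k.$ By Proposition C, all
$k\in{\mathcal K}$ satisfy $(-1)^k=\epsilon.$ Apply Theorem \ref{t4} with $r=2$ and $d=s,$ taking for the $\xi_\nu$ the numbers $1$
and $L(k,f),$ $k\in{\mathcal K}.$ This gives the required lower bound for $|{\mathcal K}|.$

Let $k\in{\mathcal K}.$ The $\varphi(q)/2$ numbers of Proposition C are linearly independent and lie in $K\pi^k.$ The number $1$
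lies outside $K\pi^k,$ and $L(k,f)$ lies outside $K+K\pi^k.$ Together they form $\varphi(q)/2+2$ linearly independent
elements of the span of (\ref{cm}).
\end{proof}

If $\varphi(q)=2,$ then $\varphi(q)/2+2$ is the number of terms in (\ref{cm}).

\begin{corollary} \label{co3}
For each of $q=3,4,6,$ the strong Chowla-Milnor conjecture holds for infinitely many even $k$ and for infinitely many
odd $k.$ In particular, $1,$ $\pi^{2n},$ $\beta(2n)$ are linearly independent over $\Q$ for infinitely many $n.$
\end{corollary}

\section{Products of a fixed weight} \label{S8}

Let ${\mathcal P}_w(f)$ be the $\Q$-span of the numbers
$$
\pi^jL(k_1,f)\cdots L(k_m,f), \qquad j+k_1+\dots+k_m=w,
$$
where $j,m\ge0$ and $k_1,\dots,k_m\ge2.$

\begin{theorem} \label{t7}
Let $f$ be a non-zero periodic function with algebraic values, and let $\varepsilon>0.$ Then
$\dim_{\Q}{\mathcal P}_w(f)\ge w^{1-\varepsilon}$ for all large $w.$
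\end{theorem}

The proof uses the following standard consequence of Proposition D.

\begin{lemma} \label{l5}
Let $A$ be a $\Q$-subspace of a number field $K.$ Suppose that $1\in A$ and that $A$ generates $K$ as a field. Then
$\dim A^j\ge\min\bigl([K:\Q],\frac{j}{2}\dim A\bigr)$ for all $j\ge1.$
\end{lemma}
\begin{proof}
Let $H$ be the field $\{x\in K: xA^j\subset A^j\},$ and put $B=HA.$ Then $H\subset A^j$ and $B^j=A^j.$ If $A\subset H,$ then
$H=K$ and $A^j=K.$ Otherwise $\dim B\ge2\dim H.$ For $k\le j$ the stabilizer of $B^k$ is contained in $H,$ so repeated use
of Proposition D gives
$$
\dim A^j\ge j\dim B-(j-1)\dim H\ge\tfrac{j}{2}\dim B\ge\tfrac{j}{2}\dim A.
$$
This proves the lemma.
\end{proof}

\subsection*{Proof of Theorem \ref{t7}.}
Put $\vartheta_k=L(k,f)/\pi^k$ and $A_w=\pi^{-w}{\mathcal P}_w(f).$ The space $A_w$ is spanned by the products
$\vartheta_{k_1}\cdots\vartheta_{k_m}$ of weight $k_1+\dots+k_m\le w.$ Hence $1\in A_s,$ and $A_s^j\subset A_w$ whenever $js\le w.$ If some
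$\vartheta_k$ is transcendental, then $\dim A_w\ge w/k$ and we are done.

Suppose that all the $\vartheta_k$ are algebraic, and let $K_s=\Q(\vartheta_2,\dots,\vartheta_s).$ Theorem \ref{t4} with $\delta=1,$ $d=s$ and
arbitrary $r$ gives $[K_s:\Q]\ge s^{1-o(1)}.$ Put
$$
a=\liminf_{w\to\infty}\frac{\log\dim A_w}{\log w}\ge0
$$
and assume that $a<1.$ For large $w,$ take $s=\lfloor w^{1/(2-a)}\rfloor$ and $j=\lfloor w/s\rfloor\ge s^{1-a}/2.$ By Lemma \ref{l5},
$$
\dim A_w\ge\min\bigl([K_s:\Q],\tfrac{j}{2}\dim A_s\bigr)\ge s^{1-o(1)}.
$$
Therefore $a\ge1/(2-a),$ that is, $(1-a)^2\le0.$ This contradiction shows that $a\ge1.$ \qed

\medskip
For the Riemann zeta function the extra powers of $\pi$ are not needed.

\begin{corollary} \label{co4}
Let $\varepsilon>0.$ For all large $w,$ the products $\zeta(k_1)\cdots\zeta(k_m)$ with $k_1,\dots,k_m\ge2$ and $k_1+\dots+k_m=w$ span
a space of dimension at least $w^{1-\varepsilon}$ over $\Q.$
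\end{corollary}
\begin{proof}
Denote this space by $\pi^w{\mathcal Z},$ and keep the notation of the last proof with $f=1.$ Since $\vartheta_2=1/6,$ the space
${\mathcal Z}$ contains every product of the $\vartheta_k$ whose weight is at most $w$ and has the parity of $w.$ Hence
$A_{w-3}\subset{\mathcal Z}+\vartheta_3^{-1}{\mathcal Z}$ and $\dim{\mathcal Z}\ge\frac12\dim A_{w-3}.$ Now apply Theorem \ref{t7} with
$\varepsilon/2$ in place of $\varepsilon.$
\end{proof}

\end{document}
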